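# Centers of parabolic subgroups generate undistorted right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue, for every Artin group, of Koberda's theorem on powers of Dehn twists. Given finitely many irreducible spherical parabolic subgroups in arbitrary position, large powers of their central elements generate an undistorted right-angled Artin group. If none of the subgroups contains another, the same holds for arbitrary elements of these subgroups after multiplication by large central elements.

## 1. Introduction

Let $S$ be a finite set, with numbers $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for $s\ne t$. The associated *Artin group* is
$$A=\langle S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\rangle .$$
Imposing $s^2=1$ gives the Coxeter group $W$. Each $T\subseteq S$ generates a *special subgroup* $A_T$, which is the Artin group on $T$ [vdL83]. Conjugates of special subgroups are called *parabolic*. We call $T$, and every conjugate of $A_T$, *spherical* if $W_T$ is finite, and *irreducible* if the Coxeter diagram of $T$ is nonempty and connected.

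If $T$ is irreducible and spherical, the center of $A_T$ is infinite cyclic and contains the square of the Garside element $\Delta_T$ [BS72, Del72]. For each irreducible spherical parabolic subgroup $P$, fix an expression $P=gA_Tg^{-1}$ and set
$$z_P=g\Delta_T^2g^{-1},\qquad P^+=gA_T^+g^{-1},$$
where $A_T^+$ is the positive monoid. Every element of $P$ lies in $P^+$ after multiplication by a power of $z_P$.

The Center Conjecture asserts that the center of $A$ comes entirely from its spherical direct factors. Jankiewicz and Montee reduced it to the cone points of the defining graph [JM24]. It now follows in general from [JS23] and the proof of the $K(\pi,1)$-conjecture [OAI26a]. This leaves the problem of how the centers of different parabolic subgroups interact. In a braid group these elements are Dehn twists, and large powers of finitely many Dehn twists generate a right-angled Artin group [Kob12], which is undistorted [Run21]; see also [CLM12].

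**Question.** In an arbitrary Artin group, which relations hold among large powers of elements $z_{P_1},\dots,z_{P_r}$?

Crisp and Paris answered this for the standard generators [CP01]. For special subgroups, the expected answer is the Generalized Tits Conjecture of Jankiewicz and Schreve [JS22]. They proved it for locally reducible groups and for spherical groups not of type $E_n$. They also showed that the usual surface representations cannot prove it in types $E_7$ and $E_8$. For non-special parabolic subgroups, Cumplido, Gebhardt, González-Meneses and Wiest determined when $z_P$ and $z_Q$ commute in a spherical Artin group [CGGW19]. There are also versions of Koberda's theorem for hierarchically hyperbolic groups [OP25].

We answer the question for all Artin groups and all parabolic subgroups, and we control the geometry of the resulting subgroup. Call two distinct parabolic subgroups *adjacent* if one contains the other or if they commute elementwise.

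**Theorem 1.1.** *Let $P_1,\dots,P_r$ be distinct irreducible spherical parabolic subgroups of an Artin group $A$, and let*
$$R=\langle x_1,\dots,x_r\mid [x_i,x_j]=1\text{ if $P_i$ and $P_j$ are adjacent}\rangle .$$
*There is an $N$ with the following property. Let $n_i\ge N$ and $u_i\in P_i^+$, with $u_i=1$ whenever $P_i$ contains some other $P_j$. Then*
$$x_i\longmapsto u_i\,z_{P_i}^{\,n_i}$$
*defines an injective homomorphism $R\to A$, and this homomorphism is a quasi-isometric embedding.*

The constant $N$ does not depend on the $u_i$. It must depend on the family, since a family can contain $P$, $Q$ and $z_P^nQz_P^{-n}$. When the $P_i$ are special and all $u_i=1$, injectivity is the statement conjectured in [JS22].

Call $g\in A$ a *virtual multitwist* if some nonzero power of $g$ is a product of powers of pairwise commuting elements $z_P$.

**Corollary 1.2.** *Let $A$ be any Artin group.*

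1. *For distinct irreducible spherical parabolic subgroups $P,Q$, the elements $z_P,z_Q$ commute if and only if $P,Q$ are adjacent. Otherwise all sufficiently large powers of them freely generate a free group.*
2. *Any finitely many virtual multitwists have nonzero powers lying in a common undistorted right-angled Artin subgroup. In particular, any two have nonzero powers that commute or freely generate a free group.*

Both parts are immediate from Theorem 1.1, together with Baudisch's theorem that two non-commuting elements of a right-angled Artin group generate a free group [Bau81]. Koberda's theorem also treats arbitrary pseudo-Anosov maps on subsurfaces. We do not prove a corresponding statement for arbitrary elements of $A$.

The proof replaces the surface by complexes of modules over a zigzag algebra [KS02, HK01]. The boundary curve of $P$ is replaced by a doubly infinite periodic complex, which we call a *spiral*. A large power of $z_P$ turns a short piece of a transverse spiral into a long piece of a $P$-spiral. Twists that commute with $z_P$ shorten such a piece by only a bounded amount. Tracking the positions of these pieces gives a lower bound on word length.

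The ping-pong scheme is modelled on [Kob12, CLM12]. Keating earlier used homological ping-pong for two spherical twists [Kea14], and the relation between Garside elements and periodic resolutions appears in work of Grant [Gra15]. To treat arbitrary labels we use the construction of Heng and Licata [HL24], in the framed form of [OAI26b]. The results we need from that preprint are stated in Theorem 4.1.

## 2. Spirals over Zigzag Algebras

### 2.1. Twists

Let $\Gamma$ be a finite graph without loops, possibly with multiple edges. Its *zigzag algebra* $Z$ over $\mathbb C$ has a basis consisting of:

- an idempotent $e_v$ of weight $0$ for each vertex;
- two opposite arrows of weight $1$ for each edge;
- an element $x_v$ of weight $2$ for each vertex.

An arrow starting at $v$ followed by its opposite equals $x_v$. All other products of basis elements of positive weight vanish. The algebra is symmetric, so projective and injective modules coincide. Let $F_v=Ze_v$, and let $L_v$ be its simple top.

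Modules are finite-dimensional and graded by weight, and $\langle1\rangle$ raises weights by one. The word *degree* always means cochain degree. We work in the homotopy category of possibly unbounded complexes. We write $\operatorname{Hom}^*$ for the sum of the morphism spaces over all shifts $[i]\langle j\rangle$.

If $X$ is a bounded complex of projectives, then $\operatorname{Hom}^*(X,Y)$ and $\operatorname{Hom}^*(Y,X)$ vanish together, by duality. Every complex of projectives is homotopy equivalent to a unique *minimal* one, whose differentials lie in the radical.

For a set $U$ of vertices, let $e_U=\sum_{u\in U}e_u$ and $Z_U=e_UZe_U$. A module is *$U$-projective* if it is a sum of weight shifts of the $F_u$ with $u\in U$. The functor $e_U$ identifies these with the projective $Z_U$-modules. Let $\mathcal D_U$ consist of the complexes homotopy equivalent to bounded complexes of $U$-projectives. For $G\in\mathcal D_U$ and $X$ bounded, $e_U$ induces bijections
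$$\operatorname{Hom}(G,X)\cong\operatorname{Hom}_{D^b(Z_U)}(e_UG,e_UX),\qquad \operatorname{Hom}(X,G)\cong\operatorname{Hom}_{D^b(Z_U)}(e_UX,e_UG).\tag{2.1}$$

The functor $t_v$ is tensor product with the bimodule complex $F_v\otimes e_vZ\to Z$, placed in degrees $-1,0$. It has an inverse, given by a complex in degrees $0,1$. These functors satisfy the braid relations of $\Gamma$ [KS02, HK01]. A word $g$ of length $|g|$ in the $t_v^{\pm1}$ therefore acts by tensor product with a bimodule complex in degrees $[-|g|,|g|]$, whose terms are projective on each side.

If $g$ is a positive word in the $t_u$ with $u\in U$, then $X$ is naturally a degreewise split subcomplex of $gX$, and $gX/X$ consists of $U$-projectives. Vector space duality, combined with reversal of arrows, exchanges $t_v$ and $t_v^{-1}$. We use it to reduce statements about negative words to positive ones.

Call $U$ *Dynkin* if it spans a connected graph of type $A$, $D$ or $E$. Let $h$ be its Coxeter number, and put
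$$p=2h-2,\qquad \kappa=\frac h{h-1},\qquad z_U=\Delta_U^2 .$$
Let $\mathrm{St}_U$ be the quotient of $D^b(Z_U)$ by the perfect complexes. It is equivalent to the stable category of graded $Z_U$-modules [Buc21], and so is a Krull–Schmidt category. We write $\Omega$ for the syzygy functor. The next lemma collects standard facts.

**Lemma 2.1.** *Let $U$ be Dynkin.*

1. *Every indecomposable non-projective $Z_U$-module $M$ has the form $\Omega^iL_u\langle j\rangle$, and $\Omega^pM\cong M\langle2h\rangle$. In particular there are finitely many such modules up to weight shift.*
2. *The shifts of any one $L_u$ generate $\mathrm{St}_U$ as a thick subcategory.*
3. *On $\mathcal D_U$, the functor $z_U$ is isomorphic to $[p]\langle2h\rangle$.*

*Proof.* By [BBK02], the module $\Omega^kL_u$ is generated in weight $k$ for $0\le k\le h-2$, and $\Omega^{h-1}L_u\cong L_{u^*}\langle h\rangle$ for an involution $*$ of $U$. When $|U|=1$ this is clear directly.

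The almost split sequence containing $F_u$ gives a triangle
$$\Omega L_u\to\bigoplus_{w\sim u}L_w\langle1\rangle\to\Omega^{-1}L_u\langle2\rangle .$$
Since $U$ is connected, (2) follows. The Auslander–Reiten translate is $\Omega^2$. So, ignoring weights, the $\Omega^iL_u$ and the projectives form a finite component of the Auslander–Reiten quiver. By Auslander's theorem this component is everything [ARS95], which proves (1).

For (3), let $c_0,c_1$ be the products of the $t_u$ over the two parts of the bipartite graph $U$. Then $\Delta_U$ is an alternating product of $h$ such factors, starting with either one. Apply it to $L_u\in D^b(Z_U)$, beginning with the factor that does not contain $t_u$. This factor fixes $L_u$. Each later factor takes the cone of a projective cover, and so replaces $\Omega^kL_u[k]$ by $\Omega^{k+1}L_u[k+1]$. Hence $z_UL_u\cong L_u[p]\langle2h\rangle$ for all $u$.

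It follows that $z_U$ is this shift composed with the twist by a graded automorphism of $Z_U$ fixing the idempotents. As $U$ is a tree, the automorphism agrees up to an inner one with $x\mapsto\tau^{\operatorname{wt}x}x$ for some $\tau\in\mathbb C^*$. Twisting by the latter is isomorphic to the identity on graded modules. ∎

### 2.2. Spirals and windows

Let $M$ be an indecomposable non-projective $Z_U$-module. Splice its minimal projective and injective resolutions, and regard the result as a complex $C$ of $U$-projectives. Any shift of $C$ is a *$U$-spiral*. There are finitely many up to shifts. The complex $e_UC$ is acyclic, and $C\cong C[p]\langle2h\rangle$. For bounded $X$ we have [Buc21]
$$\operatorname{Hom}^*(C,X)\cong\operatorname{Hom}^*_{\mathrm{St}_U}(M,e_UX).\tag{2.2}$$

**Lemma 2.2.** *Let $X$ be bounded and indecomposable, and suppose $\operatorname{Hom}^*(C,X)=0$ for some $U$-spiral $C$. Then $X\in\mathcal D_U$, or $e_UX$ is acyclic.*

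*Proof.* By (2.2) and Lemma 2.1, $e_UX$ is perfect. So it is isomorphic in $D^b(Z_U)$ to $e_UG$ for some $G\in\mathcal D_U$. By (2.1), this isomorphism and its inverse lift to maps $G\to X\to G$ whose composite is the identity. Thus $G$ is zero or is all of $X$. ∎

**Definition 2.3.** A *block* is a pair $B=(g,U)$, where $g$ is a word in the $t_v^{\pm1}$ and $U$ is Dynkin. It is *standard* if $g$ is empty. We put $\mathcal D_B=g\mathcal D_U$, and write $h_B,p_B,\kappa_B$ for the constants of $U$.

The *spirals of $B$* are the complexes $gC$, where $C$ is a $U$-spiral. A *twist of size $n\ne0$ in $B$* is a functor $g\,u\,z_U^n\,g^{-1}$, where $u$ is a word in the $t_v$ with $v\in U$, positive if $n>0$ and negative if $n<0$. The twist is *central* if $u$ is empty.

Blocks $B,B'$ are *nested* if one of $\mathcal D_B,\mathcal D_{B'}$ contains the other. They are *orthogonal* if $\operatorname{Hom}^*(\mathcal D_B,\mathcal D_{B'})=0$. Otherwise they are *transverse*.

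A spiral of $B$ is periodic. After a weight shift, its term in degree $i$ has weights $-\kappa_Bi+O(1)$.

For a complex $C$ and an interval $I=[a,b]$, define a subcomplex and a quotient complex of $C$ by
$$C_I=(C^a\to\dots\to C^{b-1}\to\ker d^b),\qquad \bar C_I=(\operatorname{coker}d^{a-1}\to C^{a+1}\to\dots\to C^b).$$
Let $\rho_I\colon C_I\to\bar C_I$ be the natural map. We say that $Y$ **carries $C$ on $I$** if $\rho_I$ factors through $Y$ in the homotopy category. We write $I^{-c}=[a+c,b-c]$, and use $\sigma$ for brutal truncations.

**Lemma 2.4.**

1. *If $X,X'$ are concentrated in $I$, every composite $X\to C\to X'$ factors through $\rho_I$. Hence carrying passes to subintervals, and depends only on the homotopy type of $C$.*
2. *If $Y$ carries $C$ on $I$, then $gY$ carries $gC$ on $I^{-|g|}$.*
3. *If $C$ is a minimal complex of projectives and $Y$ carries $C$ on $I$, then $C^i$ is a summand of $Y^i$ for all $i\in I^{-2}$.*
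4. *For a spiral $C$ of a block there is a $c$ such that, for every $I$, each morphism $C_I\to\bar C_I$ induces a scalar multiple of $\rho_J$ on $J=I^{-c}$.*

*Proof.* (1) A chain map $X\to C$ lands in $C_I$, and a chain map $C\to X'$ factors through $\bar C_I$.

(2) Apply $g^{-1}$ to the map $\rho_{I^{-|g|}}$ of $gC$. The result factors through $C$, and its source and target are concentrated in $I$. Now use (1).

(3) In degree $i$, the composite through $Y$ differs from the identity by $dk+kd$ for a homotopy $k$. This difference is in the radical, so the composite is invertible.

(4) First let $C$ be a $U$-spiral. The morphism $\pi$ gives an endomorphism of $\sigma_{I^{-1}}C$, and hence of a syzygy of $e_UC$. By Lemma 2.1(1), the stable endomorphism ring of this syzygy is $\mathbb C$. So for some scalar $\lambda$, the map $\pi-\lambda$ is stably zero on it. Projectivity to the left and injectivity to the right then give $\pi-\lambda=dk+kd$ in all degrees of $I^{-1}$. The two boundary terms vanish on passing to $C_{I^{-1}}\to\bar C_{I^{-1}}$.

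For $gC$, put $r=|g|+1$. There are inclusions $(gC)_{I^{-r}}\subseteq g(C_I)$ and $g(C_{I^{-r}})\subseteq(gC)_I$ of subcomplexes of $gC$, and dual surjections of quotients. Restrict $\pi$ along these, apply $g^{-1}$, use the first case, and apply $g$ again. ∎

## 3. Twists Create and Preserve Spirals

### 3.1. Transverse blocks

A morphism in $\mathrm{St}_U$ is *non-radical* if the identity of some indecomposable object factors through it.

**Lemma 3.1.** *Let $C$ be a spiral of a block $B$ that is transverse to the standard block $U$. Then $e_U\rho_I$ is non-radical in $\mathrm{St}_U$ for all sufficiently long intervals $I$.*

*Proof.* Write $B=(g,T)$ and $C=gC'$.

*Step 1: $e_U\rho_I\neq0$ in $\mathrm{St}_U$ for some $I$.* Suppose that it is zero for all $I$.

Assume first that $e_UC$ is acyclic. Then $\operatorname{Hom}^*(C',g^{-1}F_u)=0$ for all $u\in U$. By Lemma 2.2, each $F_u$ either lies in $\mathcal D_B$ or is orthogonal to it. Adjacent vertices have nonzero morphisms between their projectives, so the same alternative holds for all $u\in U$. This contradicts transversality.

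Assume now that $H^i(e_UC)\ne0$ for some $i$. Take a very long interval $I$ centered at $i$. The map $e_U\rho_I$ factors in $D^b(Z_U)$ through a perfect complex. By (2.1), there is a composite
$$\pi\colon C_I\to G\to\bar C_I,$$
with $G$ a bounded complex of $U$-projectives, such that $e_U\pi=e_U\rho_I$ in $D^b(Z_U)$. By Lemma 2.4(4), $\pi$ induces $\lambda\rho_J$ on a long interval $J$ around $i$. Looking at $H^i(e_UC)$ shows that $\lambda=1$. So $G$ carries $C$ on $J$. By Lemma 2.4(3) and periodicity, the minimal model of $C$ consists of $U$-projectives.

Consequently $\operatorname{Hom}^*(C',g^{-1}L_v)=0$ for every $v\notin U$. The complex $g^{-1}L_v$ is indecomposable. It is not in $\mathcal D_T$, because $L_v$ is not perfect. Lemma 2.2 gives $\operatorname{Hom}^*(gF_t,L_v)=0$ for all $t\in T$ and $v\notin U$. Thus the minimal model of each $gF_t$ is $U$-projective, and $\mathcal D_B\subseteq\mathcal D_U$. This again contradicts transversality.

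*Step 2: counting.* For $X\in\mathrm{St}_U$, let
$$\|X\|=\sum_M\dim\operatorname{Hom}(M,X),$$
summed over the isomorphism classes of indecomposable objects. This number is invariant under shifts and subadditive in triangles. By Lemma 2.1(1), it is at most a constant $c_0$ times the number of indecomposable summands of $X$.

If $\varphi\colon X\to X'$ is radical, then the multiplicity of $M$ in $X'$ is at most
$$\dim\operatorname{coker}\operatorname{Hom}(M,\varphi)\le\dim\operatorname{Hom}(M,\operatorname{cone}\varphi).$$
Hence $\|X'\|\le c_0\|\operatorname{cone}\varphi\|$.

The kernel and cokernel of $\rho_I$ are each a single module of bounded dimension. So $\|\operatorname{cone}e_U\rho_I\|$ is bounded independently of $I$.

On the other hand, let $I_0$ be the interval found in Step 1. Suppose that $I$ contains disjoint translates $I_1,\dots,I_k$ of $I_0$ by multiples of $p_B$. By Lemma 2.4(1), the diagonal map $\bigoplus\rho_{I_j}$ factors through $\rho_I$. Each summand is nonzero in $\mathrm{St}_U$, so $\|e_U\bar C_I\|\ge k$. For large $k$, the map $e_U\rho_I$ therefore cannot be radical. ∎

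**Lemma 3.2.** *Let $U$ be Dynkin. Let $\varphi\colon X\to X'$ be a morphism of complexes concentrated in $[a,b]$, such that $e_U\varphi$ is non-radical in $\mathrm{St}_U$. Suppose that $\varphi$ factors through $Y$, and let $f$ be a twist of size $n$ in the standard block $U$. Then $fY$ carries a $U$-spiral on*
$$[b-np+2,\ a-2]\ \text{ if } n>0,\qquad [b+2,\ a+|n|p-2]\ \text{ if } n<0,$$
*provided this interval has positive length.*

*Proof.* By duality we may assume $n>0$. For $v\in U$, Lemma 2.1(3) shows that $f^{-1}F_v$ is homotopy equivalent to a complex in degrees $\ge np$. Hence $E=e_UfX$ has no cohomology in degrees greater than $b-np$. Also, $fX$ is $U$-projective in degrees less than $a$. So on $K=[b-np+1,a-1]$ the complex $E$ is exact and consists of projectives.

Fix $i$ in the interior of $K$, and let $M_X$ be the module of cycles of $E$ in degree $i$. The complexes $E/e_UX$ and $\sigma_{<i}E$ are perfect, and $\sigma_{\ge i}E$ is quasi-isomorphic to $M_X[-i]$. This gives isomorphisms
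$$e_UX\cong E\cong M_X[-i]\qquad\text{in }\mathrm{St}_U .$$
They are natural, and the same applies to $X'$. Since $e_U\varphi$ is non-radical, there are an indecomposable non-projective module $M$ and module maps
$$M\to M_X\to M_{X'}\to M$$
with invertible composite, where the middle map is induced by $f\varphi$.

Let $C$ be the $U$-spiral for which $M$ is the module of cycles of $e_UC$ in degree $i$. By exactness, projectivity and injectivity, the outer maps extend to chain maps
$$\sigma_KC\to\sigma_KfX\to\sigma_KfX'\to\sigma_KC .$$
As $C$ is minimal, the composite is invertible in every degree of $K$. After adjusting the first map, we may assume that the composite is the identity. Then $\rho_{K^{-1}}$ factors through $f\varphi$, and hence through $fY$. ∎

Write $I_B(x,n)$ for the interval with endpoints $x$ and $x-np_B$. In the statements below, an assertion about an interval of nonpositive length is vacuous.

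**Proposition 3.3.** *Let $B=(g,U)$ be a block. For all sufficiently large $c$, the following hold for every twist $f$ of size $n$ in $B$.*

1. *If $Y$ has a direct summand $gL_u$ with $u\in U$, then $fY$ carries a spiral of $B$ on $I_B(0,n)^{-c}$.*
2. *Let $B'$ be a fixed block transverse to $B$, on which $c$ may depend. If $Y$ carries a spiral of $B'$ on $[x,x+c]$, then $fY$ carries a spiral of $B$ on $I_B(x,n)^{-c}$.*

*Proof.* By Lemma 2.4(2), we may assume that $B$ is standard. For (1), apply Lemma 3.2 to the identity of $L_u$. For (2), apply it to $\rho_I$, where $I$ starts at $x$ and has the fixed length supplied by Lemma 3.1. One length suffices because $B'$ has finitely many spirals up to shifts. ∎

### 3.2. Nested and orthogonal blocks

**Proposition 3.4.** *Let $B,B'$ be blocks that are orthogonal, or nested with $h_B\ne h_{B'}$. There is a $c$ with the following property. Suppose that $Y$ carries a spiral of $B$ on $I$, and let $f$ be a twist of size $m$ in $B'$.*

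1. *If $\mathcal D_B\not\subseteq\mathcal D_{B'}$, then $fY$ carries a spiral of $B$ on $I^{-c}$.*
2. *If $\mathcal D_B\subseteq\mathcal D_{B'}$ and $f$ is central, then $fY$ carries a spiral of $B$ on $I^{-c}-mp_{B'}$.*

*Proof.* By Lemma 2.4(2), we may assume that $B'$ is a standard block $U$. Write $B=(g,T)$, let $C=gC'$ be the spiral, and let $I=[a,b]$. After a weight shift, $C^i$ has weights $-\kappa_Bi+O(1)$.

We use the following consequence of Lemma 2.1(1). If a $Z_U$-module has weights $j+O(1)$, then the $k$-th term of its minimal projective resolution has weights $j+\kappa_Uk+O(1)$.

(1) By duality we may assume $m>0$. The complex $e_UC$ is acyclic. In the nested case this holds because $\operatorname{Hom}^*(\mathcal D_B,C)=0$. In the orthogonal case it holds because $C$ is built from the complexes $gC'^{\,i}\in\mathcal D_B$, finitely many of which contribute to each degree.

Let $J=[a,b-c]$. We claim that for large $c$, the natural map
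$$e_U\bar C_I\to e_U\bar C_J\quad\text{is zero in }D^b(Z_U).\tag{3.1}$$
By acyclicity, it can be identified with $e_U\sigma_{\le b}C\to e_U\sigma_{\le b-c}C$.

If the blocks are orthogonal and $c\ge2|g|$, this map factors through $e_Ug(\sigma_{\le b-c+|g|}C')$, which is acyclic.

If the blocks are nested, the map is a class of weight zero in $\operatorname{Ext}^c(M_b,M_{b-c})$, where $M_i=\operatorname{coker}e_Ud^{i-1}$. The $c$-th term of the resolution of $M_b$ has weights $-\kappa_Bb+\kappa_Uc+O(1)$. The module $M_{b-c}$ has weights $-\kappa_Bb+\kappa_Bc+O(1)$. Since $\kappa_U\ne\kappa_B$, the class vanishes for large $c$. This proves (3.1).

Since $f$ is a positive word, there is a triangle $G\to\bar C_I\to f\bar C_I$ with $G\in\mathcal D_U$. By (2.1) and (3.1), the composite $G\to\bar C_I\to\bar C_J$ is zero. So $\bar C_I\to\bar C_J$ extends over $f\bar C_I$. By naturality of $X\to fX$, the map $\rho_J$ equals the composite
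$$C_J\to C_I\to fC_I\xrightarrow{\ f\rho_I\ }f\bar C_I\to\bar C_J .$$
It therefore factors through $fY$.

(2) Here $\operatorname{Hom}^*(C,L_v)=0$ for $v\notin U$. So we may replace $C$ by its minimal model, which consists of $U$-projectives. Let $J=I^{-c}$. We claim that for large $c$, the inclusion $C_J\to C_I$ factors through an object $G\in\mathcal D_U$.

Let $M=\ker d^b$. Lift the minimal projective resolution of $e_UM$ to a complex $H$ of $U$-projectives with a map $H\to M$. Let $E$ be the cone of this map, so that $e_UE$ is acyclic. There is a triangle
$$M[-b]\to C_I\to\sigma_{[a,b-1]}C ,$$
whose third term lies in $\mathcal D_U$ and so has no morphisms to shifts of $E$. Hence $M[-b]\to E[-b]$ extends to a map $\psi\colon C_I\to E[-b]$.

By the octahedral axiom, the fiber $G_\infty$ of $\psi$ is an extension of $\sigma_{[a,b-1]}C$ by $H[-b]$. We may thus take $G_\infty$ to be a bounded above complex of $U$-projectives.

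In degree $i\le b-c$, the complex $C_J$ has weights $-\kappa_Bi+O(1)$, whereas $E[-b]$ has weights $-\kappa_Bb+\kappa_U(b-i)+O(1)$. These differ by $(\kappa_U-\kappa_B)(b-i)+O(1)$. For large $c$ there is therefore no nonzero chain map $C_J\to E[-b]$. So the inclusion $C_J\to C_I$ lifts to $G_\infty$. The lift lands in the bounded subcomplex $G=\sigma_{\ge a}G_\infty$, which proves the claim.

Dually, $\bar C_I\to\bar C_J$ factors through some $G'\in\mathcal D_U$. Thus $\rho_J$ factors through a morphism $\chi\colon G\to G'$, and $\chi$ factors through $\rho_I$ and hence through $Y$. By Lemma 2.1(3), $f\chi$ is isomorphic to $\chi[mp_U]\langle2mh_U\rangle$. The same shift of $\rho_J$ therefore factors through $fY$. ∎

## 4. Parabolic Subgroups of Artin Groups

### 4.1. The categorical action

We use the following results of [OAI26b, §1.2, §2 and §8]. The construction is a framed version of that of [HL24]. In it, $\Lambda$ is the set of simple objects of a fusion category, $d_\lambda$ is the dimension of $\lambda$, and the functors in (3) are tensor products with objects of that category. The statements in (3) about adjoints and summands are the existence of duals there.

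**Theorem 4.1** ([OAI26b]). *There are a finite set $\Lambda$, positive numbers $d_\lambda$ for $\lambda\in\Lambda$, and for each $X\subseteq S$ a graph $\Gamma^X$ on the vertex set $(S\sqcup\{f,o\})\times\Lambda$, with the following properties.*

1. *The subgraph on $S\times\Lambda$ does not depend on $X$. Vertices with the same first coordinate are not adjacent, and there are no edges between $\{f\}\times\Lambda$ and $X\times\Lambda$. The assignment $s\mapsto\prod_\lambda t_{(s,\lambda)}$ defines an action of $A$, by bimodule complexes up to homotopy, over the zigzag algebra of $\Gamma^X$.*
2. *If $s\neq t$ and $m_{st}<\infty$, the sum of $d_\mu$ over the edges from $(s,\lambda)$ to vertices $(t,\mu)$ is $2\cos(\pi/m_{st})\,d_\lambda$. If $T$ is spherical, the components $U$ of $T\times\Lambda$ are Dynkin, and $\Delta_T$ acts as the product of the $\Delta_U$.*
3. *There is a family of exact functors on bounded complexes of projectives, closed under adjoints, which commute with $A$ and preserve the first coordinates of projectives. For any $s,\lambda,\mu$, the module $F_{(s,\mu)}$ is a summand of the image of $F_{(s,\lambda)}$ under one of them.*
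4. *An element $a\in A$ lies in $A_X$ if and only if $aF_{(f,\lambda)}\cong F_{(f,\lambda)}$ for all $\lambda$.*

We work over $\Gamma^\emptyset$. By (4), an element of $A$ that fixes every object up to isomorphism is trivial.

Let $P=gA_Tg^{-1}$ be irreducible and spherical. Let $h_P$ be the Coxeter number of $T$, and put $\mathcal D_P=g\mathcal D_{T\times\Lambda}$. The *blocks of $P$* are the pairs $(g,U)$, where $U$ is a component of $T\times\Lambda$. They are pairwise orthogonal, and $\mathcal D_P$ is the direct sum of their categories.

By (2), each such $U$ projects onto $T$. The matrix $(2\cos(\pi/m_{st}))_{s\ne t\in T}$, with zero diagonal, has Perron eigenvalue $2\cos(\pi/h_P)$. Multiplying its Perron eigenvector by the $d_\lambda$ gives a positive eigenvector of the adjacency matrix of $U$, with the same eigenvalue. So every block of $P$ has Coxeter number $h_P$.

Call distinct $P,Q$ *compatible* if $\mathcal D_P$ and $\mathcal D_Q$ are nested or orthogonal.

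**Lemma 4.2.** *Let $P\ne Q$ be irreducible spherical parabolic subgroups.*

1. *If $\mathcal D_P$ and $\mathcal D_Q$ are orthogonal, then $P$ and $Q$ commute elementwise.*
2. *If $\mathcal D_Q\subseteq\mathcal D_P$, then $Q\subset P$ and $h_Q<h_P$. Each block of $Q$ is contained in one block of $P$ and is orthogonal to the others.*
3. *If $P,Q$ are not compatible, then each block of $P$ is transverse to some block of $Q$.*

*Proof.* Write $Q=gA_{T'}g^{-1}$. The functor $gt_vg^{-1}$ is the spherical twist along $gF_v$. It depends only on the isomorphism class of $gF_v$, and it fixes every object orthogonal to $gF_v$ [ST01; OAI26b, §2].

(1) Each element of $P$ fixes the objects $gF_v$ for $v\in T'\times\Lambda$. So it commutes, as a functor, with the generators of $Q$. By faithfulness it commutes with them in $A$.

(2) Conjugate so that $P=A_T$. The minimal models of the $gF_v$, for $v\in T'\times\Lambda$, are $(T\times\Lambda)$-projective. They are computed in the zigzag algebra of $S\times\Lambda$, so the same holds over $\Gamma^T$. There they are orthogonal to every $F_{(f,\lambda)}$. The generators of $Q$ thus fix these projectives, and $Q\subset A_T$ by Theorem 4.1(4).

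A parabolic subgroup contained in $A_T$ is parabolic in $A_T$ [BP23]. So $Q$ is conjugate to $A_{T''}$ for a proper subset $T''\subset T$. Passing to $W$ shows that $T''$ is irreducible with Coxeter number $h_Q$. Strict monotonicity of the Perron eigenvalue gives $h_Q<h_P$.

Finally, each $gF_v$ is indecomposable, so it lies in a single block of $P$. Adjacent vertices give the same block.

(3) Let $B$ be a block of $P$. Its vertex set meets $\{s\}\times\Lambda$ for every $s$ in the type of $P$. By Theorem 4.1(3), the images of $\mathcal D_B$ under the functors there generate $\mathcal D_P$ up to summands. These functors preserve $\mathcal D_Q$. They also preserve its orthogonal, since the family is closed under adjoints.

Hence, if $\mathcal D_B$ is contained in $\mathcal D_Q$ or orthogonal to it, then so is $\mathcal D_P$. By symmetry, if $\mathcal D_B$ contains a block of $Q$, then $\mathcal D_Q\subseteq\mathcal D_P$. If $B$ is transverse to no block of $Q$, one of these three cases occurs. ∎

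### 4.2. Proof of Theorem 1.1

Fix $P_1,\dots,P_r$. A *syllable of type $i$ and size $n\ne0$* is an element $u\,z_{P_i}^n$, where $u\in P_i^+$ if $n>0$ and $u^{-1}\in P_i^+$ if $n<0$. We require $u=1$ if $P_i$ contains another $P_j$. Such a syllable acts as a product of commuting twists of size $n$, one in each block of $P_i$.

By Lemma 4.2, syllables of distinct compatible types commute. A product of syllables is *reduced* if between any two syllables of the same type lies one of a different, incompatible type. Let $|w|$ denote word length in $A$.

**Proposition 4.3.** *There are $N$ and $K$ such that every reduced product $w=w_L\cdots w_1$ of syllables, of sizes $n_l$ with $|n_l|\ge N$, satisfies*
$$\sum_l|n_l|\le K|w|+K .$$

*Proof.* Each $P_i$ has at most $k=|\Lambda|$ blocks. Choose $c$ valid for all instances of Propositions 3.3 and 3.4 among these blocks, with $c\ge p_B+4$ for each of them. Set $N=9rkc$. Let $Y$ be the direct sum, over all these blocks $(g,U)$, of one complex $gL_u$ with $u\in U$.

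*Step 1: reordering the word.* Give each syllable a starting time $\tau_l$. It is the maximum of $\tau_{l'}+|n_{l'}|$ over those $l'<l$ whose type is equal to or incompatible with that of $w_l$, and it is $0$ if there are none. Let $D_l=[\tau_l,\tau_l+|n_l|)$, and let $H$ be the largest right endpoint.

Syllables whose intervals meet have distinct compatible types. In particular, intervals of the same type are disjoint, so
$$\sum_l|n_l|\le rH.\tag{4.1}$$

Since the product is reduced, the maximum defining $\tau_l$ is never attained by a syllable of the same type. Working backwards from $H$, we find syllables $y_1,\dots,y_q$, of sizes $m_1,\dots,m_q$, with two properties. Their intervals partition $[0,H)$ in this order, and consecutive ones have incompatible types.

Reorder all the syllables by starting time, applying $y_j$ first among those that start with it. This only exchanges commuting syllables. We obtain
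$$w=(v_qy_q)\cdots(v_1y_1),$$
where $v_j$ is the product of the other syllables that start during the interval of $y_j$. Each of them has a type distinct from, and compatible with, that of $y_j$. Starting times of a single type differ by at least $N$. So $v_j$ has at most $2r|m_j|/N$ syllables.

By Lemma 4.2(3), we can successively choose blocks $B_j$ of the type of $y_j$ so that $B_j$ is transverse to $B_{j+1}$. As a functor, $v_jy_j$ equals $v_j'f_j$. Here $f_j$ is a twist of size $m_j$ in $B_j$, and $v'_j$ is a product of at most $3rk|m_j|/N$ twists in other blocks.

By Lemma 4.2, each of these other blocks is orthogonal to $B_j$, or is nested with it and has a different Coxeter number. If it contains $B_j$, the twist is central. Proposition 3.4 therefore applies to every factor of $v_j'$. We get integers $e_j$ and $\delta_j\le3rkc|m_j|/N$, independent of $I$ and $Y'$, such that
$$Y'\text{ carries a spiral of $B_j$ on }I\ \Longrightarrow\ v_j'Y'\text{ carries a spiral of $B_j$ on }I^{-\delta_j}+e_j .\tag{4.2}$$

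*Step 2: following two windows.* Let $Y_j=(v_jy_j)\cdots(v_1y_1)Y$. We claim that, for $j\ge1$, the complex $Y_j$ carries spirals of $B_j$ on two intervals $[a_j,a_j+c]$ and $[a'_j,a'_j+c]$ with
$$a'_j-a_j\ge|m_1|+\dots+|m_j| .$$

Put $Y_0=Y$ and $a_0=a_0'=0$. Apply Proposition 3.3, using part (1) for $j=1$ and part (2) for $j>1$, and then apply (4.2). This shows that $Y_j$ carries spirals of $B_j$ on both
$$I_{B_j}(a_{j-1},m_j)^{-(c+\delta_j)}+e_j\qquad\text{and}\qquad I_{B_j}(a'_{j-1},m_j)^{-(c+\delta_j)}+e_j .$$
We have $p_{B_j}\ge2$, and
$$3c+2\delta_j\le\frac{9rkc\,|m_j|}{N}=|m_j| .$$
So both intervals have length at least $c$. Take the leftmost subinterval of length $c$ in the first, and the rightmost in the second. Then
$$a_j'-a_j=a'_{j-1}-a_{j-1}+|m_j|p_{B_j}-3c-2\delta_j\ \ge\ a'_{j-1}-a_{j-1}+|m_j| ,$$
which proves the claim.

*Step 3: word length.* The minimal model of a spiral has a nonzero term in every period. By Lemma 2.4(3), any complex homotopy equivalent to $wY$ has nonzero terms in two degrees that differ by at least $H-c$.

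Each generator of $A$ acts by a word of length $k$ in the $t_v$. So $wY$ is homotopy equivalent to a complex concentrated in degrees of absolute value at most $k|w|+c'$, where $c'$ depends only on $Y$. Hence $H\le2k|w|+2c'+c$, and (4.1) completes the proof. ∎

*Proof of Theorem 1.1.* Let $R'$ be the right-angled Artin group on $x_1,\dots,x_r$ in which $x_i,x_j$ commute when $P_i,P_j$ are compatible. Take $N$ from Proposition 4.3. By Lemma 4.2, the assignment $x_i\mapsto u_iz_{P_i}^{n_i}$ defines a homomorphism $\Phi\colon R'\to A$.

Write $x\in R'$ as a product of powers $x_i^e$ with the smallest number of factors. The image of $x_i^e$ is $u_i^ez_{P_i}^{en_i}$, a syllable of size $en_i$. The resulting product of syllables is reduced, since otherwise two factors could be merged. Proposition 4.3 gives
$$|x|_{R'}\le K|\Phi(x)|+K .$$
So $\Phi$ is a quasi-isometric embedding, and its kernel is finite. As $R'$ is torsion-free, $\Phi$ is injective.

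It remains to see that $R'=R$. Compatible subgroups are adjacent by Lemma 4.2. Conversely, if $P_i,P_j$ are adjacent, then $z_{P_i}$ and $z_{P_j}$ commute. Injectivity of $\Phi$ in the case where all $u_i=1$ then forces $P_i,P_j$ to be compatible. ∎
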